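# On the local isometric embedding of surfaces whose Gauss curvature changes sign along singular curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $g$ be a smooth metric near a point of a surface, with Gauss curvature $K$. Suppose that in some smooth chart $K$ is a nonvanishing smooth multiple of a real analytic function. We prove that, for every $k$, a neighborhood of the point has a $C^k$ isometric embedding in $\mathbb R^3$. The metric need not be analytic, and nothing is assumed about the sign of $K$ or about the number, multiplicities and mutual contact of the branches of $\{K=0\}$. In particular, the result applies to all curvature germs outside a set of infinite codimension. The same conclusion holds for Monge–Ampère equations of mixed type in the plane. The proof rests on a nonsmooth vector field tangent to $\{K=0\}$, which replaces the scaling field of the generalized Tricomi operator.

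## §1. Introduction

We consider, near the origin of $\mathbb R^2$, the equation
$$\det(\nabla_{ij}z)=K(x)\,\psi(x,z,\nabla z)\,\det(g_{ij}),\tag{1.1}$$
where $g$ is a smooth metric, $\nabla_{ij}$ is its covariant Hessian, $K$ and $\psi$ are smooth, and $\psi(0,0,0)>0$. Two cases are treated together.

- $K$ is the Gauss curvature of $g$ and $\psi=1-|\nabla z|_g^2$. This is the Darboux equation, which governs isometric embeddings in $\mathbb R^3$.
- $g$ is Euclidean. For $\psi=(1+|\nabla z|^2)^2$ this is the equation of prescribed Gauss curvature.

We assume $K(0)=0$ and $\nabla K(0)=0$, since the other cases are known ([6], [15]), and we impose one of the following conditions.

$(A_1)$ In some smooth chart, $K=eF$, where $e$ is smooth, $e(0)\ne0$, and $F\not\equiv0$ is real analytic.

$(A_2)$ $K$ has finite Milnor number: $\dim\mathbb R[[x_1,x_2]]/(\partial_1K,\partial_2K)<\infty$.

$(A_3)$ $K=ef_1^{m_1}\cdots f_l^{m_l}$, where $e,f_j$ are smooth, $m_j\in\mathbb N$, $e(0)\neq0$, $f_j(0)=0$, $df_j(0)\ne0$, and any two of the curves $\{f_j=0\}$ are transversal or have contact of finite order.

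**Theorem 1.1.** *Let $K$ satisfy $(A_1)$, $(A_2)$ or $(A_3)$, and let $k\ge2$.*

*(i) If $K$ is the Gauss curvature of a smooth metric $g$, then a neighborhood of the origin has a $C^k$ isometric embedding in $\mathbb R^3$.*

*(ii) For every smooth $\psi$ with $\psi(0,0,0)>0$, the equation $\det D^2z=K(x)\psi(x,z,Dz)$ has a $C^k$ solution near the origin.*

**Remark 1.1.** *The germs of infinite Milnor number form a set of infinite codimension (see [1], [20]). So Theorem 1.1(i), together with the known cases, settles the local $C^k$ embedding problem for every curvature germ outside such a set.*

**Remark 1.2.** *Condition $(A_2)$ holds whenever the lowest homogeneous term in the Taylor series of $K$ has no repeated complex linear factor. An example is $K=\operatorname{Re}(x_1+ix_2)^m+O(|x|^{m+1})$, which changes sign across $m$ curves. As far as we know, the result is new for these germs for every $m\ge3$.*

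**Remark 1.3.** *As in [8], [14], [15] and [16], the neighborhood depends on $k$, and we do not obtain a $C^\infty$ embedding. We also do not treat every $K$ that vanishes to finite order. Some hypothesis is to be expected, since there are smooth Monge–Ampère equations of mixed type without local $C^3$ solutions [13].*

The local embedding problem for smooth metrics is classical and appears in Yau's list [21]; see [6] for its history. C.-S. Lin solved it in finite regularity when $K\ge0$ [14], and when $K(0)=0$, $\nabla K(0)\neq0$ [15]. Han, Hong and Lin [7] treated $K\le0$ under a nondegeneracy condition. Han [5] and Khuri [11] allowed $K$ to change sign to finite order across one curve, and Khuri [12] studied critical points with nonvanishing Hessian.

The closest results concern two curves. Han and Khuri [8] treated curvature vanishing to finite order on two transversal Lipschitz curves, and in [9] they obtained smooth solutions for two transversal smooth curves. T.-Y. Lin [16] treated two tangent curves. These works solve the linearized equation separately in the elliptic and hyperbolic regions and then match the solutions. With more curves, one meets hyperbolic regions enclosed between elliptic ones. In such a region a characteristic is reflected infinitely often on its way to the origin. We therefore do not divide the domain at all.

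The linearized operator can be brought to the form $\partial_t^2+\partial_ya\partial_y$ plus lower order terms, where $a$ is a nonvanishing multiple of $K$. For $a=-t^m$ this is the generalized Tricomi operator. Ruan, Witt and Yin [19] analyzed its cusp singularities by giving up smooth tangent vector fields in favor of nonsmooth ones adapted to the cusps, and by using the equation itself to control the remaining derivatives. Their estimates are organized around the scale $t\sim|\xi|^{-2/(m+2)}$.

We apply this idea to the zero set of $a$. In general no smooth scaling field is tangent to it. We construct a Lipschitz field $y\partial_y+\alpha\partial_t$ that is tangent to every branch and whose expansion rates are positive and vary only logarithmically with the scale. Combined with the equation at the scale $\rho$ of (2.9), it shows that $\int ya_yu_y^2$ is nonpositive on solutions, up to a small error. This sign gives solvability in Sobolev spaces of arbitrarily high order, with the loss of one derivative.

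Several other ingredients have known sources. Lipschitz fields tangent to analytic sets go back to Mostowski [18], and the almost additivity of $\zeta\log|\zeta|$ is due to Kalton and Peck [10]. The scale $\rho$ is that of the Fefferman–Phong uncertainty principle [2]. The multiplier method is that of Friedrichs [3], and our use of the Sobolev order resembles Melrose's radial point estimates [17]. The reduction in §5 follows [15] and [6].

In §2 we construct the vector field, and in §3 we prove estimates at a fixed frequency. The linear equation is solved in §4 and equation (1.1) in §5. Theorem 1.1 is deduced in §6.

Throughout, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ are the $L^2$ norm and inner product, $\|\cdot\|_s$ is the $H^s$ norm, and $\langle\xi\rangle=(1+\xi^2)^{1/2}$.

## §2. A nonsmooth vector field tangent to the zero set

**Lemma 2.1.** *Under any of $(A_1)$–$(A_3)$, there is a smooth chart centered at the origin in which*
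$$K=e_0\prod_{j=1}^m\zeta_j,\qquad \zeta_j=x_1-\phi_j(x_2).\tag{2.1}$$
*Here $m\ge2$, $e_0$ is smooth and nonvanishing, and the $\phi_j$ are continuous complex functions, smooth for $x_2\ne0$. They satisfy $\phi_j(0)=0$ and $|\phi_j'|+|x_2\phi_j''|\le C$. On each side of $x_2=0$, complex conjugation permutes the $\phi_j$, and each difference $\phi=\phi_j-\phi_k$ either vanishes identically or satisfies*
$$C^{-1}|x_2|^q\le|\phi|\le C|x_2|^q,\qquad x_2\phi'=\big(q+O(|x_2|^c)\big)\phi\tag{2.2}$$
*for some $q\ge1$ and $c>0$.*

**Proof.** By Tougeron's theorem ([20], [1]), a smooth germ with finite Milnor number is a polynomial in a suitable smooth chart. Hence $(A_2)$ implies $(A_1)$.

Under $(A_1)$, let $m$ be the order of $F$ at $0$. After a linear change of variables, $\partial_1^mF(0)\neq0$. In the Weierstrass polynomial of $F$, the coefficient of $x_1^{m-j}$ is $O(|x_2|^j)$, so the roots are $O(|x_2|)$. By Puiseux's theorem, on each side of $0$ they are convergent series in a fractional power of $|x_2|$, and all exponents are at least $1$. The assertions follow.

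Under $(A_3)$, choose the $x_1$-axis transversal to all the curves. Then $f_j$ is a nonvanishing multiple of $x_1-\phi_j(x_2)$ with $\phi_j$ smooth, and we repeat $\phi_j$ exactly $m_j$ times. ∎

We fix this chart. The linearized equation will be written in coordinates $t=x_1$, $y=Y(x)$, and its leading coefficient will be $a=eK$. Here $Y$ and $e$ are smooth real functions on a fixed neighborhood of $0$, with
$$Y(0)=0,\qquad|\nabla Y(0)-(0,1)|\le\delta,\qquad\|Y\|_{C^2}+\|e\|_{C^2}+\|1/e\|_{C^0}\le M.\tag{2.3}$$
The number $\delta>0$ is small. Put
$$Q_\delta=\{|t|<\delta,\ |y|<\delta\},\qquad\varepsilon=1/\log(1/\delta).$$
Constants denoted by $C$, and those implicit in $O(\cdot)$, depend on $K$ and $M$ (later also on $s$ and $N$), but not on $\delta$. Constants $C_*$ may also depend on $\delta$. In $Q_{2\delta}$ we have $|a|\le C\delta^2$ and $|\nabla a|\le C\delta$.

Let $\bar q\ge1$ bound all the exponents in (2.2). For $R>0$ set
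$$\ell(R)=\ell(R,x_2)=\min\Big\{\bar q,\ \max\Big\{1,\frac{\log R}{\log|x_2|}\Big\}\Big\},$$
with $\ell=1$ when $x_2=0$. Since $\ell=1$ for $R\ge|x_2|$, for $|x_2|\le C\delta$ we have
$$|\partial_R\ell|+|\partial_{x_2}\ell|\le\frac{C\varepsilon}R.\tag{2.4}$$
Consequently, for $0<|\zeta|\le R$,
$$|\zeta|\,\big|\ell(R)-\ell(|\zeta|)\big|\le C\varepsilon|\zeta|\log\frac R{|\zeta|}\le C\varepsilon(R-|\zeta|).\tag{2.5}$$
We write $d=\min_j|\zeta_j|$.

**Lemma 2.2.** *There is a real Lipschitz function $\alpha$ on $Q_{2\delta}$ such that, almost everywhere, $|\alpha|\le C\delta$, $|\nabla\alpha|\le C$, $\alpha_t\ge0$, and*
$$ya_y+(\alpha a)_t=\Big(\sum_{j=1}^m\ell(|\zeta_j|)+\ell(d)+O(\varepsilon)\Big)a.\tag{2.6}$$
*Moreover, in $Q_{2\delta}$,*
$$a_y^2\le C(a_t^2+|a|),\qquad \partial_t\operatorname{Re}\zeta_j\ge\tfrac12.\tag{2.7}$$

**Proof.** *Step 1. A field in the $x$ variables.* For $1\le j\le m$ put
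$$\alpha_j=x_2\phi_j'+\ell(|\zeta_j|)\zeta_j,$$
where the last term is $0$ if $\zeta_j=0$. By (2.4), $\alpha_j$ is Lipschitz, $|\nabla\alpha_j|\le C$, and $\partial_1\alpha_j=\ell(|\zeta_j|)+O(\varepsilon)$.

Let $\phi=\phi_j-\phi_k=\zeta_k-\zeta_j$ and $R=|\zeta_j|+|\zeta_k|$. By (2.2), $x_2\phi'=\ell(|\phi|)\phi+O(\varepsilon|\phi|)$. Applying (2.5) to $\phi$, $\zeta_j$ and $\zeta_k$, we get
$$\alpha_j-\alpha_k=\ell(R)(\phi+\zeta_j-\zeta_k)+O(\varepsilon R)=O\big(\varepsilon(|\zeta_j|+|\zeta_k|)\big).\tag{2.8}$$

Where $K\ne0$, define
$$\omega_j=\frac{|\zeta_j|^{-2}}{\sum_k|\zeta_k|^{-2}},\qquad\alpha_0=\sum_{j=1}^m\omega_j\alpha_j.$$
The function $\alpha_0$ is real, by conjugation symmetry. We have $\omega_j\le d^2/|\zeta_j|^2$ and $|\nabla\omega_j|\le C\omega_j/d$.

At a given point choose $i$ with $|\zeta_i|=d$. Then (2.8) gives $|\alpha_0-\alpha_i|\le C\varepsilon d$, and hence $|\alpha_0-\alpha_j|\le C\varepsilon|\zeta_j|$ for every $j$. Also
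$$\nabla\alpha_0=\sum_j\omega_j\nabla\alpha_j+\sum_j(\alpha_j-\alpha_i)\nabla\omega_j=\sum_j\omega_j\nabla\alpha_j+O(\varepsilon).$$
Thus $\alpha_0$ extends continuously to $\{K=0\}$, a set contained in finitely many Lipschitz graphs. The extension is Lipschitz, with $\alpha_0(0)=0$ and $|\nabla\alpha_0|\le C$. Since $\omega_j\log(|\zeta_j|/d)\le C$, we get $\partial_1\alpha_0=\ell(d)+O(\varepsilon)$. The field $V_0=x_2\partial_2+\alpha_0\partial_1$ satisfies
$$V_0\zeta_j=\alpha_0-\alpha_j+\ell(|\zeta_j|)\zeta_j=\big(\ell(|\zeta_j|)+O(\varepsilon)\big)\zeta_j.$$

*Step 2. Passage to the $(t,y)$ variables.* Let $C_0=1+2\max_j\sup|\phi_j'|$. Take $\chi_0\in C_0^\infty(\mathbb R)$ equal to $1$ on $[-C_0,C_0]$, and put
$$W=\partial_2+B\partial_1,\qquad B=\chi_0(x_1/x_2)\,\alpha_0/x_2.$$
Then $|B|\le C$ and $|\nabla B|\le C/|x|$. Where $|x_1|\le C_0|x_2|$ we have $W=V_0/x_2$, and elsewhere $|\zeta_j|\ge|x|/C$. In both cases $|W\zeta_j|\le C|\zeta_j|/|x|$.

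By (2.3), $\nabla(Y-x_2)=O(\delta)$. Hence
$$WY=1+O(\delta),\qquad\nabla(WY)=O(\delta/|x|),\qquad\nabla(Y-V_0Y)=O(\delta).$$
So $\mu=(Y-V_0Y)/WY$ satisfies $|\mu|\le C\delta|x|$ and $|\nabla\mu|\le C\delta$. The field $V=V_0+\mu W$ has $VY=Y$, which means that
$$V=y\partial_y+\alpha\partial_t,\qquad\alpha=\alpha_0+\mu B.$$

Since $\nabla(\mu B)=O(\delta)$ and $\partial_t=\partial_1+O(\delta)\partial_2$, we obtain $\alpha_t=\ell(d)+O(\varepsilon)\ge0$ and $\partial_t\operatorname{Re}\zeta_j\ge\frac12$. Furthermore $V\zeta_j=(\ell(|\zeta_j|)+O(\varepsilon))\zeta_j$ and $V(ee_0)=O(\delta)$. This proves (2.6).

Finally, $W=(WY)\partial_y+B\partial_t$ and $|Wa|\le C|a|/|x|\le C|a|^{1/2}$, because $m\ge2$. This proves the first inequality of (2.7). ∎

Let $\lambda_0$ be a power of $2$ with $\lambda_0\ge\delta^{-(m+2)/2}$. For $\lambda\ge\lambda_0$ define $\rho=\rho_\lambda(t,y)>0$ by
$$\lambda^2\rho^2\prod_{j=1}^m(|\zeta_j|+\rho)=1.\tag{2.9}$$
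Then
$$\rho\le\delta,\qquad|\nabla\rho|\le C,\qquad|a|\le C(\lambda\rho)^{-2},\tag{2.10}$$
where the second bound follows by logarithmic differentiation of (2.9). No constant below depends on $\lambda$.

**Lemma 2.3.** *For each $\lambda\ge\lambda_0$ there is a Lipschitz function $\gamma$ on $Q_{2\delta}$ with*
$$0\le\gamma\le C,\qquad|\nabla\gamma|\le\frac{C\varepsilon}\rho,\qquad|ya_y+(\alpha a)_t-\gamma a|\le\frac{C\varepsilon}{(\lambda\rho)^2}.\tag{2.11}$$

**Proof.** Take $\gamma=\sum_j\ell(|\zeta_j|+\rho)+\ell(d+\rho)$. The gradient bound follows from (2.4) and (2.10). By (2.5),
$$\big|\ell(|\zeta_j|+\rho)-\ell(|\zeta_j|)\big|\,|a|\le C\varepsilon\rho\prod_{k\ne j}|\zeta_k|\le C\varepsilon(\lambda\rho)^{-2}.$$
Since $d$ is one of the $|\zeta_j|$, the last inequality of (2.11) follows from (2.6). ∎

## §3. Some estimates at a fixed frequency

In this section $P=\partial_t^2+a\partial_y^2$, $\lambda\ge\lambda_0$, functions are real, and norms are taken over $Q_\delta$.

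**Lemma 3.1.** *If $u$ is smooth and vanishes for $|t|\ge\delta$, then*
$$\lambda^{-2}\|u_{yy}/\rho\|\le C\big(\|u_t\|+\lambda^{-2}\|u_{tyy}\|+\delta\|Pu\|\big).\tag{3.1}$$

**Proof.** Fix $y$ and $|t_0|\le\delta$, and let $\rho_0=\rho(t_0,y)$. By (2.10), for a small $c>0$ we have $\rho_0/2\le\rho\le2\rho_0$ on $I=(t_0-c\rho_0,t_0+c\rho_0)$.

By (2.7), each set $\{t:|\operatorname{Re}\zeta_j|<|I|/(8m)\}$ is an interval of length at most $|I|/(2m)$. So there is an interval $J\subset I$ of length $|I|/(2m+2)$ on which $|\zeta_j|\ge|I|/(8m)$ for all $j$. On $J$ the function $a$ has one sign, and $|a|\ge C^{-1}(\lambda\rho_0)^{-2}$.

Choose $\varphi\in C_0^\infty(J)$ with $0\le\varphi\le1$, $|\varphi'|\le C/\rho_0$ and $\int\varphi\ge\rho_0/C$. Then
$$\int\varphi\,a\,u_{yy}\,dt=\int\varphi\,Pu\,dt+\int\varphi'u_t\,dt.$$
By the mean value theorem, at some $t_1\in J$,
$$\lambda^{-2}\rho_0^{-1/2}|u_{yy}(t_1,y)|\le C\big(\rho_0\|Pu\|_{L^2(I)}+\|u_t\|_{L^2(I)}\big).$$
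Also
$$\|u_{yy}/\rho\|_{L^2(I)}\le C\big(\rho_0^{-1/2}|u_{yy}(t_1,y)|+\|u_{tyy}\|_{L^2(I)}\big).$$
Cover $[-\delta,\delta]$ by such intervals, with overlap at most $2$. Summing the squares and integrating in $y$ gives (3.1). ∎

Set
$$[u]_\lambda^2=\|u_t\|^2+\|u/\rho\|^2+\lambda^{-2}\|u_y/\rho\|^2.$$

**Lemma 3.2.** *For $u\in C_0^\infty(Q_\delta)$,*
$$\|a_yu_y\|^2+\|au_y\|^2\le C\big([u]_\lambda^2+\delta^2\|Pu\|^2\big),\tag{3.2}$$
$$\int ya_yu_y^2\le C\varepsilon\big([u]_\lambda^2+\|Pu\|^2\big).\tag{3.3}$$

**Proof.** By (2.10),
$$\int|a|u_y^2\le C[u]_\lambda^2,\qquad\|au_y\|+\|u\|\le C\delta[u]_\lambda.\tag{3.4}$$
For any Lipschitz function $A$, multiplying $Pu$ by $Au_t$ and integrating by parts gives
$$\int(Aa)_tu_y^2=\int A_tu_t^2+2\int(Aa)_yu_tu_y+2\int Au_tPu.\tag{3.5}$$
Take $A=a_t$, which is $O(\delta)$. By (2.7) and (3.4),
$$\|a_tu_y\|^2\le C[u]_\lambda^2+C[u]_\lambda\|a_tu_y\|+C\delta[u]_\lambda\|Pu\|.$$
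Another use of (2.7) yields (3.2).

Next, multiplying $Pu$ by $\gamma u$ gives
$$\int\gamma au_y^2=-\int\gamma u_t^2-\int\gamma_tuu_t-\int(\gamma a)_yuu_y-\int\gamma uPu.$$
Combining this with (3.5) for $A=\alpha$, we obtain
$$\begin{aligned}\int ya_yu_y^2={}&-\int(\gamma+\alpha_t)u_t^2+\int\big(ya_y+(\alpha a)_t-\gamma a\big)u_y^2-\int\gamma_tuu_t\\&-\int(\gamma a)_yuu_y-\int\gamma uPu-2\int(\alpha a)_yu_tu_y-2\int\alpha u_tPu.\end{aligned}$$
The first term on the right is nonpositive. By (2.11), the second and third terms and the term containing $\gamma_y$ are at most $C\varepsilon[u]_\lambda^2$. Every remaining term contains one of $u$, $au_y$, $\alpha$. By (3.2), (3.4) and $|\alpha|\le C\delta$, these terms are at most $C\delta([u]_\lambda^2+\|Pu\|^2)$. This proves (3.3). ∎

## §4. Solvability of linear equations of mixed type

Fix integers $s\ge3$ and $N\ge1$. For $0<\tau\le1$ put
$$\|u\|_{j,\tau}=\|u\|_j+\tau\|u\|_{j+N},\qquad|\varphi|_{j,\tau}=\|\varphi\|_{C^j}+\tau\|\varphi\|_{C^{j+N}}.$$
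No constant will depend on $\tau$. This uniformity is the tameness needed in §5. We consider
$$L=\partial_t^2+\partial_ya\partial_y+ab\,\partial_y+c,\tag{4.1}$$
where $a,b,c$ are smooth, real and supported in a fixed compact set. In a fixed neighborhood of $0$, $a$ is as in §2. We assume
$$|a|_{s+14,\tau}+|b|_{s+14,\tau}+|c|_{s+14,\tau}\le M.\tag{4.2}$$

Let $D=-i\partial_y$ and
$$\Lambda(\xi)=\langle\xi\rangle^{s+1}+\tau\langle\xi\rangle^{s+N+1},\qquad\nu(\xi)=\xi\Lambda'(\xi)/\Lambda(\xi).$$
Then $|\Lambda^{(j)}|\le C_j\langle\xi\rangle^{-j}\Lambda$, $\Lambda(\xi+\eta)\le C\Lambda(\xi)\Lambda(\eta)$, and $\nu\ge1$ for $|\xi|\ge1$.

By a *symbol* we mean a function $p(\xi)$, with values in $\mathbb C$ or in the space of square summable sequences, such that $p(-\xi)=\overline{p(\xi)}$ and $|p^{(j)}|\le C_j\langle\xi\rangle^{-j}$. A *dyadic symbol* is a symbol $p=(p_\lambda)$, where $\lambda\ge\lambda_0$ runs over powers of $2$ and $p_\lambda$ is supported in $\lambda/2\le|\xi|\le2\lambda$.

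**Lemma 4.1.** *Let $p$ be a symbol. Let $\varphi$ and $f$ be real, with $\varphi$ supported in a fixed interval in $y$.*

*(i) If $|\varphi|_{s+12,\tau}\le C$ and $q=p/\Lambda$, then*
$$q(D)(\varphi f)=\varphi q(D)f-i\varphi_yq'(D)f-\tfrac12\varphi_{yy}q''(D)f+Sf,$$
*where $\|\langle D\rangle^jSf\|\le C\|\langle D\rangle^{j-3}\Lambda^{-1}f\|$ for $0\le j\le3$.*

*(ii) If $\|\varphi\|_{C^6}\le C$, then $\|[p(D),\varphi]f_y\|\le C\|f\|$.*

*(iii) If in addition $p$ is real, then*
$$\big|\langle\varphi|p|^2(D)f_y,f_y\rangle-\langle\varphi p(D)f_y,p(D)f_y\rangle\big|\le C\|f\|^2.$$
*If $p$ is real and scalar, then also $|\langle\varphi p(D)f,f_y\rangle|\le C\|f\|^2$.*

**Proof.** Fix $t$ and take Fourier transforms in $y$. Each expression then has a kernel $\hat\varphi(\xi-\eta)\kappa(\xi,\eta)$, and we apply Young's inequality.

In (i), $\kappa$ is the remainder in the second order Taylor expansion of $q(\xi)$ at $\eta$. Hence
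$$|\kappa|\le C\langle\xi-\eta\rangle^6\Lambda(\xi-\eta)\langle\eta\rangle^{-3}\Lambda(\eta)^{-1}.$$
This suffices, because $\int|\hat\varphi(\xi)|\langle\xi\rangle^9\Lambda(\xi)\,d\xi\le C$.

In (ii), $\kappa=i\eta(p(\xi)-p(\eta))$. In (iii), the symmetrized kernels are constant multiples of $\xi\eta|p(\xi)-p(\eta)|^2$ and $\xi p(\eta)-\eta p(\xi)$. All three are $O(\langle\xi-\eta\rangle^4)$. ∎

**Proposition 4.2.** *There are $\delta>0$ and $0<\delta'<\delta/4$, depending only on $K,M,s,N$, with the following property. If (2.3) and (4.2) hold, then*
$$\|\Lambda^{-1}v\|\le C_*\|\langle D\rangle\Lambda^{-1}Lv\|\qquad\text{for all real }v\in C_0^\infty(Q_{\delta'}).\tag{4.3}$$
*For this, (4.2) is needed only with $s+13$ in place of $s+14$.*

**Proof.** Put $w=\Lambda^{-1}v$, $G=\Lambda^{-1}Lv$, and
$$\mathcal E=\|w_t\|^2+\|a_yw_y\|^2+\|aw_y\|^2,\qquad\mathcal R=\|\langle D\rangle G\|^2+\|w\|^2.$$
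The constants $C$ and $C_*$ will not depend on $\delta'$.

*Step 1. The conjugated equation.* By Lemma 4.1(i), for any symbol $p$,
$$p(D)G=Pp(D)w+a_y(p+\xi p'-\nu p)(D)w_y+ab\,p(D)w_y+S_0w,$$
where $\|S_0w\|\le C\|w\|$. With Lemma 4.1(ii), this gives
$$\|Pp(D)w\|^2\le C(\mathcal E+\mathcal R).\tag{4.4}$$
For $p=1$ the expansion reads, more precisely,
$$G=w_{tt}+aw_{yy}+a_y(1-\nu(D))w_y+abw_y+\sum_{j=1}^3\varphi_j\sigma_j(D)w+S_1w.\tag{4.5}$$
Here $\|\langle D\rangle S_1w\|\le C\|w\|$, and the pairs $(\varphi_j,\sigma_j)$ are
$$\big(\tfrac12a_{yy},\ \xi^2\Lambda(1/\Lambda)''\big),\qquad\big(-(a_y+ab)_y,\ \nu\big),\qquad(c,\ 1).$$
In particular, they are real.

We have $v=\varphi v$ for a cutoff $\varphi(y)$ supported in $|y|<\delta/2$. So Lemma 4.1(i) also gives the tail estimate
$$\sum_{j\le2}\|\partial_y^jp(D)w\|_{L^2(|y|\ge\delta/2)}\le C_*\|w\|.\tag{4.6}$$

*Step 2. Control of $\mathcal E$.* Let $\chi(y)$ be a cutoff supported in $|y|<\delta$ and equal to $1$ for $|y|\le\delta/2$. For a dyadic symbol $p$, set $u_\lambda=\chi\,p_\lambda(D)w$.

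Apply Lemma 3.1 to the two functions $\lambda^2\partial_y^{-2}p_\lambda(D)w$ and $\lambda\partial_y^{-1}p_\lambda(D)w$. Both come from dyadic symbols, so (4.4) applies to them. Since $|\chi'|\le C/\delta\le C\lambda$, we obtain
$$\sum_\lambda[u_\lambda]_\lambda^2\le C\|w_t\|^2+C\delta^2(\mathcal E+\mathcal R).\tag{4.7}$$
By (4.4) and (4.6),
$$\sum_\lambda\|Pu_\lambda\|^2\le C\mathcal E+C_*\mathcal R.\tag{4.8}$$

Now choose a real dyadic symbol $p$, and a real symbol $p_0$ supported in $|\xi|\le\lambda_0$, such that $p_0^2+\sum_\lambda p_\lambda^2=1$. Lemma 4.1(ii) and (4.6) give
$$\|a_yw_y\|^2+\|aw_y\|^2\le C\sum_\lambda\big(\|a_y\partial_yu_\lambda\|^2+\|a\partial_yu_\lambda\|^2\big)+C_*\|w\|^2.$$
By (3.2), (4.7) and (4.8), it follows that $\mathcal E\le C\|w_t\|^2+C\delta^2\mathcal E+C_*\mathcal R$. Thus, for small $\delta$,
$$\mathcal E\le C\|w_t\|^2+C_*\mathcal R.\tag{4.9}$$

*Step 3. The main identity.* Fix $\beta\in C_0^\infty(\mathbb R)$, independent of $\delta$, with $\beta(y)=y$ near $0$ and $M|\beta|\le\frac12$. For small $\delta$ we have $\beta=y$ on $|y|\le\delta$. Multiply (4.5) by
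$$\beta w_y-\big(1-\tfrac12\beta'-\beta b\big)w$$
and integrate by parts. The terms $\varphi_j\sigma_j(D)w$ contribute $O(\|w\|^2)$, by Lemma 4.1(iii). The terms containing $\beta abw_y^2$ cancel. We obtain
$$\int(1-\beta b)w_t^2+\int(1-\beta')aw_y^2=\big\langle\beta a_y\big(\nu(D)-\tfrac12\big)w_y,w_y\big\rangle+O\big(\mathcal R+\|w\|\mathcal E^{1/2}\big).\tag{4.10}$$
The second integral on the left is at most $C_*\|w\|^2$ in absolute value, by (4.6).

Put $\tilde p_\lambda=(\nu-\frac12)^{1/2}p_\lambda$. This is a real dyadic symbol, and
$$\nu-\tfrac12=\sum_\lambda\tilde p_\lambda^2+\big(\nu-\tfrac12\big)p_0^2.$$
Let $\tilde u_\lambda=\chi\tilde p_\lambda(D)w$. By Lemma 4.1(iii) and (4.6), and then by (3.3), (4.7) and (4.8),
$$\big\langle\beta a_y\big(\nu(D)-\tfrac12\big)w_y,w_y\big\rangle\le\sum_\lambda\int ya_y(\partial_y\tilde u_\lambda)^2+C_*\|w\|^2\le C\varepsilon\mathcal E+C_*\mathcal R.$$
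Inserting this and (4.9) into (4.10) gives
$$\tfrac12\|w_t\|^2\le C\varepsilon\|w_t\|^2+C_*\mathcal R.$$
Fix $\delta$ so that $C\varepsilon\le\frac14$. Since $w$ vanishes for $|t|\ge\delta'$, we have $\|w\|\le2\delta'\|w_t\|$. Hence
$$\|w\|^2\le C_*\delta'^2\big(\|\langle D\rangle G\|^2+\|w\|^2\big),$$
and (4.3) follows when $\delta'$ is small. ∎

**Proposition 4.3.** *For suitable $\delta$ and $\delta'$, depending only on $K,M,s,N$, assume (2.3) and (4.2). Then for every real $f\in C_0^\infty(\mathbb R^2)$ there is a real solution $u\in H^{s+N}(Q_{\delta'})$ of $Lu=f$ in $Q_{\delta'}$ with*
$$\|u\|_{s,\tau}\le C_*\|f\|_{s+1,\tau}.\tag{4.11}$$

**Proof.** The transpose of $L$ has the form (4.1), with $b$ and $c$ replaced by $-b$ and $c-(ab)_y$. Apply Proposition 4.2 to the transpose. The Hahn–Banach theorem then gives a solution in $Q_{\delta'}$ with
$$\|\langle D\rangle^{-1}\Lambda u\|\le C_*\|\Lambda f\|.$$
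This controls the $y$-derivatives in (4.11). Repeated use of the equation shows that $u\in H^{s+N}(Q_{\delta'})$.

To estimate the other derivatives, let $j\in\{s,s+N\}$, and let $M_j$ be the sum of the $C^j$ norms of $a,b,c$. The equation and the usual product estimate give, on $Q_{\delta'}$,
$$\|\partial_t^ju\|\le\|f\|_{j-2}+C_*\big(\|u_{yy}\|_{j-2}+\|u\|_{j-1}+M_j\|u\|_2\big).$$
On a rectangle, for every $\eta>0$,
$$\|u_{yy}\|_{j-2}+\|u\|_{j-1}\le\eta\|\partial_t^ju\|+C_\eta\big(\|\partial_y^ju\|+\|u\|\big),$$
and $\|u\|_j$ is controlled by $\|\partial_t^ju\|+\|\partial_y^ju\|+\|u\|$.

For $j=s$, we use $M_s\le M$ and $\|u\|_2\le\|u\|_{s-1}$ to bound $\|u\|_s$. For $j=s+N$, we multiply by $\tau$ and use $\tau M_{s+N}\le M$. ∎

## §5. Local existence of solutions to equation (1.1)

We work in the chart of Lemma 2.1 and set
$$\Phi(z)=\frac{\det(\nabla_{ij}z)}{\det(g_{ij})}-K\psi(x,z,\nabla z).$$
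In both cases of §1, the Gauss curvature $K_g$ of $g$ is a smooth multiple of $K$.

Prescribe $z=x_2^2/2$ and $\partial_1z=0$ on $x_1=0$. Near the origin the equation $\Phi(z)=0$ can be solved for $\partial_1^2z$, so it determines all derivatives of $z$ on that line. By Borel's lemma there is a smooth $z_0$ such that
$$z_0=\tfrac12x_2^2+O(|x|^3),\qquad\Phi(z_0)=O(|x|^\infty).\tag{5.1}$$

For $z$ close to $z_0$ in $C^2$, let $H^{ij}=(\Delta_gz)g^{ij}-\nabla^i\nabla^jz$. This is the cofactor matrix of $(\nabla_{ij}z)$ divided by $\det(g_{ij})$. The Ricci identity gives $\nabla_iH^{ij}=-K_g\nabla^jz$. Hence
$$\Phi'(z)u=\operatorname{div}_g(H\,du)+K(b^j\partial_ju+b^0u),$$
where $b^0,b^1,b^2$ are smooth functions of $(x,z,\nabla z)$. With $h=H^{12}/H^{11}$ and $T=\partial_1+h\partial_2$, we have
$$H=H^{11}\,T\otimes T+\frac{K\psi+\Phi(z)}{\nabla_{22}z}\,\partial_2\otimes\partial_2.$$
Define $\mathcal L_z$ by
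$$\Phi'(z)u=\mathcal L_zu+\operatorname{div}_g\Big(\frac{\Phi(z)\,\partial_2u}{\nabla_{22}z}\,\partial_2\Big).\tag{5.2}$$
The last term will be a quadratic error in the iteration.

**Lemma 5.1.** *There is an absolute integer $r\ge7$ with the following property. For each $s\ge3$ and $N\ge1$ there are $\kappa>0$, $C>0$ and a neighborhood $U$ of $0$ such that, if $z$ is smooth, $0<\tau\le1$ and $\|z-z_0\|_{s+r,\tau}\le\kappa$, then for every smooth $f\in H^{s+N+1}(\mathbb R^2)$ there is $u\in H^{s+N}(\mathbb R^2)$ with*
$$\mathcal L_zu=f\ \text{ in }U,\qquad\|u\|_{s,\tau}\le C\|f\|_{s+1,\tau}.$$

**Proof.** Solve $TY=0$ with $Y(0,x_2)=x_2$, and put $t=x_1$, $y=Y(x)$. Then $T=\partial_t$ and $\partial_2=(\partial_2Y)\partial_y$. Therefore
$$(H^{11})^{-1}\mathcal L_z=\partial_t^2+b_0\partial_t+\partial_ya\partial_y+ab_1\partial_y+c_1,\qquad a=eK,$$
where $e=\psi\,(\partial_2Y)^2/(H^{11}\nabla_{22}z)>0$. With $E=\exp(-\frac12\int_0^tb_0\,dt)$ we get
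$$\mathcal L_z(E\tilde u)=H^{11}E\,L\tilde u,$$
where $L$ has the form (4.1). We cut off its coefficients outside a fixed neighborhood of $0$.

We use the standard tame estimates for products, compositions, flows and inverse maps (see [4]). Those for $Y$, its inverse, $E$, $e$, $b$ and $c$ lose a fixed number of derivatives of $z$. So for a fixed large $r$ and small $\kappa$, the bounds in (2.3) and (4.2) hold with some $M$ independent of $z$, $\tau$ and $\kappa$. For the same reason, the change of variables and multiplication by $E^{\pm1}$ and $1/H^{11}$ are uniformly bounded in the norms $\|\cdot\|_{s,\tau}$ and $\|\cdot\|_{s+1,\tau}$.

This $M$ determines $\delta$ and $\delta'$ in Proposition 4.3. We have $\nabla Y(0)=(-h(0),1)$, and $h(0)=0$ when $z=z_0$. After decreasing $\kappa$, we thus have $|\nabla Y(0)-(0,1)|\le\delta$.

Now apply Proposition 4.3 to a cutoff of $f/(H^{11}E)$, cut off the solution inside $Q_{\delta'}$, and return to the $x$ variables. ∎

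**Theorem 5.2.** *For every $s\ge3$, equation (1.1) has a solution $z\in C^{s+1}$ near the origin, with $|z(0)|+|\nabla z(0)|$ as small as we wish.*

**Proof.** Take $N=6r$ and $\Omega=(-\sigma,\sigma)^2\subset U$. Below, norms of $\Phi$ are taken over $\Omega$. The symbol $C_\sigma$ denotes constants bounded by a fixed power of $1/\sigma$; by scaling, the extension, interpolation and product constants on $\Omega$ are of this kind. Let $\theta_0$ be a higher fixed power of $1/\sigma$, so that $\theta_0$ exceeds all the $C_\sigma$ when $\sigma$ is small. Put $\theta_{n+1}=\theta_n^{3/2}$, and let $\Pi_n$ be the Fourier cutoff to frequencies at most $\theta_n$ in $\mathbb R^2$.

We construct smooth functions $z_n$ such that
$$\|\Phi(z_n)\|_{s+1}\le\theta_n^{-2r},\qquad\|z_n-z_0\|_{s+r+N}\le\theta_n^{2r+2},\qquad\|z_n-z_0\|_{s+r}\le\sum_{j<n}\theta_j^{-1}.\tag{5.3}$$
For $n=0$ and small $\sigma$, this follows from (5.1).

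Assume (5.3) and write $\theta=\theta_n$. By the composition estimate and interpolation,
$$\|\Phi(z_n)\|_{s+N+1}\le C_\sigma\theta^{2r+2},\qquad\|\Phi(z_n)\|_{s+2}\le C_\sigma\theta^{1-2r}.$$
Take $\tau=\theta^{-4r-2}$. Then $\|z_n-z_0\|_{s+r,\tau}\le3/\theta_0\le\kappa$. Apply Lemma 5.1 to an extension of $-\Phi(z_n)$ from $\Omega$. This gives $u_n$ with
$$\mathcal L_{z_n}u_n=-\Phi(z_n)\ \text{ in }\Omega,\qquad\|u_n\|_s\le C_\sigma\theta^{-2r},\qquad\|u_n\|_{s+N}\le C_\sigma\theta^{2r+2}.$$

Set $z_{n+1}=z_n+\Pi_nu_n$. Since
$$\|\Pi_nu_n\|_{s+r}\le C_\sigma\theta^{-r},\qquad\|\Pi_nu_n\|_{s+r+N}\le C_\sigma\theta^{3r+2},$$
the last two inequalities of (5.3) hold for $n+1$. By (5.2) and Taylor's formula,
$$\begin{aligned}\|\Phi(z_{n+1})\|_{s+1}&\le C_\sigma\Big(\|(1-\Pi_n)u_n\|_{s+3}+\|\Phi(z_n)\|_{s+2}\|\Pi_nu_n\|_{s+3}+\|\Pi_nu_n\|_{s+3}^2\Big)\\&\le C_\sigma\big(\theta^{5-4r}+\theta^{4-4r}+\theta^{6-4r}\big)\le\theta^{-3r}=\theta_{n+1}^{-2r},\end{aligned}$$
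because $r\ge7$. This closes the induction.

The sequence $z_n-z_0$ converges in $H^{s+r}$ to a function of norm at most $2/\theta_0$. The limit $z$ belongs to $C^{s+1}$ and satisfies $\Phi(z)=0$ in $\Omega$. ∎

## §6. Proof of Theorem 1.1

(i) Apply Theorem 5.2 with $\psi=1-|\nabla z|_g^2$ and $s\ge k+3$. Near the origin, $\tilde g=g-dz^2$ is a Riemannian metric of class $C^{k+3}$. Its Gauss curvature is (see [6])
$$-\frac{\Phi(z)}{(1-|\nabla z|_g^2)^2}=0.$$
Hence $\tilde g=dz_1^2+dz_2^2$ for some local coordinates $z_1,z_2$ of class $C^k$. The map $(z_1,z_2,z)$ is a $C^k$ isometric embedding of a neighborhood of the origin in $\mathbb R^3$.

(ii) Write the Euclidean metric in the chart of Lemma 2.1. The equation then takes the form (1.1) with $K_g=0$, and Theorem 5.2 gives the solution. ∎
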